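\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\KH}{\operatorname{KH}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Griff}{\operatorname{Griff}}

\title{Kato homology of rationally connected fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C25; 14F42, 14M22, 12G05}

\begin{document}

\begin{abstract}
We show that Kato homology is invariant under rationally connected fibrations of smooth complex varieties, in all degrees and over bases of any dimension. In particular, a uniruled variety of dimension $d$ has no unramified cohomology in degree $d$.
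\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a quasi-projective scheme over $\CC$, and let $A$ be either $\Z$ or $\Z/m\Z$. Write $X_{(a)}$ for the set of points of $X$ whose closure has dimension $a$. For $x\in X$, let $H^*(\CC(x),A)$ be the direct limit of the Betti cohomology groups of the dense open subsets of the closure of $x$; when $A$ is finite, this is the Galois cohomology of $\CC(x)$. The residue maps form a complex
\begin{equation}\label{kato-complex}
\cdots\to\bigoplus_{x\in X_{(2)}}H^2(\CC(x),A)\to\bigoplus_{x\in X_{(1)}}H^1(\CC(x),A)\to\bigoplus_{x\in X_{(0)}}A,
\end{equation}
whose homology $\KH_*(X,A)$ is called the \emph{Kato homology} of $X$. The complex is due to Bloch--Ogus \cite{BO}. The name comes from its arithmetic counterpart, which Kato \cite{Kato} conjectured to be exact in positive degrees for smooth projective varieties over finite fields; see Kerz--Saito \cite{KS}.

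Over $\CC$, the complex (\ref{kato-complex}) is usually not exact. Suppose that $X$ is a smooth projective variety of dimension $d$. Then the groups $\KH_a(X,A)$ are birational invariants. For $a\leq 1$ they are the singular homology groups of $X$, for $a=d$ one finds the unramified cohomology group $H^d_{\mathrm{nr}}(X,A)$, and there is an exact sequence
\begin{equation}\label{five-term}
H_3(X,\Z)\to\KH_3(X,\Z)\to\CH_1(X)/\mathrm{alg}\to H_2(X,\Z)\to\KH_2(X,\Z)\to0.
\end{equation}
Thus $\KH_2$ governs the integral Hodge conjecture for one-cycles, and $\KH_3$ governs the Griffiths group $\Griff_1(X)$.

By a \emph{rationally connected fibration} we mean a surjective projective morphism of smooth quasi-projective varieties whose general fiber is rationally connected. The following problem was singled out by Tian \cite{Tian} in his work on zero-cycles over $\CC((t))$. See L\"uders \cite{Luders} for related analogues of Kato's conjectures.

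\begin{question}\label{main-question}
Let $f\colon X\to Y$ be a rationally connected fibration. Is the map $f_*\colon\KH_a(X,A)\to\KH_a(Y,A)$ an isomorphism for every $a\geq0$?
\end{question}

A positive answer has been obtained in the following situations:
\begin{itemize}
\item[--] when $\dim X\leq3$, by Tian \cite{Tian}, building on Bloch--Srinivas \cite{BS} and Voisin \cite{Voisin};
\item[--] when $Y$ is a point and $a=2$, that is, the integral Hodge conjecture for one-cycles on rationally connected varieties, in \cite{HW1,IHC}; see also Tian--Xu \cite{TX}, who treat the Griffiths group;
\item[--] when $Y$ is a point or a projective curve and $a$ is arbitrary, as a consequence of the computation of the Lawson homology of one-cycles by Hu--Wu \cite{HW2};
\item[--] when $Y$ is arbitrary and $a\leq2$, because for $a\leq 2$ Tian \cite{Tian} had reduced the problem to the case of a point.
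\end{itemize}
To our knowledge, the question was open for every $a\geq3$ over bases of dimension at least $2$. We answer it in general.

\begin{thm}\label{mainthm}
Question \ref{main-question} has a positive answer: for $A=\Z$ and for $A=\Z/m\Z$, every rationally connected fibration $f\colon X\to Y$ induces isomorphisms $\KH_a(X,A)\xrightarrow{\sim}\KH_a(Y,A)$ for all $a\geq0$.
\end{thm}

In particular, the Kato homology of a smooth projective variety depends only on its maximal rationally connected quotient. This has the following consequences.

\begin{cor}\label{cor-complex}
Let $X$ be a smooth projective complex variety of dimension $d$.
\begin{enumerate}
\item[(a)] If $X$ is uniruled, then $H^d_{\mathrm{nr}}(X,\Z/m\Z)=0$ for all $m\geq1$.
\item[(b)] If $f\colon X\to Y$ is a rationally connected fibration, then the map $\Griff_1(X)\to\Griff_1(Y)$ is surjective. Its kernel is the finite group $H_3(Y,\Z)/(N+f_*H_3(X,\Z))$, where $N$ consists of the classes supported on closed subschemes of dimension at most $2$.
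\end{enumerate}
\end{cor}

For $d=3$, part (a) is a theorem of Colliot-Th\'el\`ene--Voisin \cite{CTV}. At the generic point of the base, Theorem \ref{mainthm} becomes a statement on Galois cohomology and Milnor $K$-theory.

\begin{cor}\label{cor-field}
Let $K$ be the function field of a complex variety of dimension $n\geq1$, and let $V$ be a smooth projective rationally connected $K$-variety of dimension $e$.
\begin{enumerate}
\item[(a)] With coefficients in $\Z/m\Z$, residues and corestrictions give an exact sequence
\[0\to H^{n+e}(K(V))\to\cdots\to\bigoplus_{x\in V_{(1)}}H^{n+1}(K(x))\to\bigoplus_{x\in V_{(0)}}H^n(K(x))\to H^n(K)\to0.\]
\item[(b)] Tame symbols and norms give an exact sequence
\[\bigoplus_{x\in V_{(1)}}K^M_n(K(x))\to\bigoplus_{x\in V_{(0)}}K^M_{n-1}(K(x))\to K^M_{n-1}(K)\to0.\]
\end{enumerate}
\end{cor}

For Fano hypersurfaces, surjectivity of the last map in (b) is part of the property $C_1^{n-1}$ of Kato--Kuzumaki \cite{KK}, proved for these fields by Izquierdo \cite{Izq}. For homogeneous spaces of connected linear groups it is due to Izquierdo--Lucchini Arteche \cite{ILA}.

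The proof of Theorem \ref{mainthm} has four steps, the first three with finite coefficients.

\begin{enumerate}
\item Suppose that $Y$ is projective and that $f$ has a rational section. The Weil restriction of $X$ along a finite map $Y\to\PP^n$ is a rationally connected variety, and the kernel of $f_*$ embeds in its Kato homology. The theorem of Hu--Wu then shows that $f_*$ is an isomorphism (Proposition \ref{section}). Weil restriction was used by de Jong to pass from an arbitrary curve to $\PP^1$ in \cite{GHS}, and Hu--Wu also reduce fibrations over a curve to rationally connected varieties \cite[\S2]{HW2}.
\item When $\dim Y\geq2$, there is usually no rational section. Our main new ingredient is Proposition \ref{descent}: Kato homology nevertheless satisfies descent along every smooth rationally connected fibration. The reason is that, by Graber--Harris--Starr \cite{GHS}, a family of curves in $Y$ lifts to $X$ after an alteration of its parameter space, and by Suslin--Voevodsky \cite{SV1} such alterations are harmless with finite coefficients.
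\item The projections in the \v Cech nerve of $f$ do have sections. However, (1) concerns projective bases, while (2) is applied over the smooth locus of $f$. The difference comes from the degenerate fibers, and it appears in homological degree one lower. A theorem of Tian, proved with the minimal model program, controls degenerate fibers in terms of smooth fibrations without loss of degree. We conclude by induction on the degree, in all dimensions at once.
\item The case $A=\Z$ follows by a decomposition of the diagonal.
\end{enumerate}

The theorems of Hu--Wu and Tian are taken from the preprints \cite{HW2} and \cite{Tian}. We state them as Theorems \ref{hu-wu} and \ref{tian} and do not reprove them. Proposition \ref{descent} and the surjectivity in Corollary \ref{cor-field}(b) are independent of both; see Remark \ref{final}.

\subsection*{Notation}
Varieties are integral and quasi-projective, over $\CC$ unless stated otherwise. Rational connectedness is understood geometrically. We fix $m\geq 1$, set $\Lambda\coloneqq\Z/m\Z$, identify $\Lambda$ with $\mu_m$, and write $\KH_a(X)$ for $\KH_a(X,\Lambda)$.

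If $f\colon X\to Y$ is proper, $\KH_*(f,A)$ denotes the homology of the cone of the induced map of complexes (\ref{kato-complex}). For $k\geq-1$, we call $f$ a \emph{$k$-equivalence} if $\KH_a(f,A)=0$ for $a\leq k+1$. This means that $f_*$ is bijective in degrees $\leq k$ and surjective in degree $k+1$.

We write $Z_r(X)$ for the group of $r$-cycles on $X$, and $z(X,r)$ for the presheaf of equidimensional relative $r$-cycles of \cite{SV2}. If $T$ is a smooth variety, $z(X,r)(T)$ is free on the subvarieties of $X\times T$ which are dominant and equidimensional of relative dimension $r$ over $T$. The presheaf $z(X,r)$ is covariant for proper morphisms. We let $\Delta^\bullet$ be the standard cosimplicial scheme over $\CC$.

\section{Preliminaries}

\subsection{Kato homology of motives}
We work in Voevodsky's category of effective motivic complexes over $\CC$ with coefficients in $\Lambda$; see \cite{Voe,MVW}. A scheme $Z$ has a motive $M(Z)$ and a motive with compact support $M^c(Z)$. The latter is represented by $z(Z,0)\otimes\Lambda$, and the two agree when $Z$ is proper. For a motive $M$ and $r\geq0$, set
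\[H_i(M,r)\coloneqq\Hom(\Lambda(r)[i],M).\]
We will use three standard facts.

First, $H_i(M^c(Z),0)$ is the Borel--Moore homology $H_i^{\mathrm{BM}}(Z(\CC),\Lambda)$, compatibly with proper push-forward and localization \cite{SV1}.

Second, by the Beilinson--Lichtenbaum theorem \cite{Voe2}, for a field $F\supset\CC$ the motivic cohomology group $H^j(F,\Lambda(q))$ is equal to $H^j(F,\Lambda)$ for $j\leq q$ and is zero for $j>q$. For a smooth variety $Z$ and $q\geq\dim Z$, the same theorem gives $H^j(Z,\Lambda(q))=H^j(Z(\CC),\Lambda)$ for all $j$. Let $\tau\colon\Lambda\to\Lambda(1)$ be the Bott element, that is, the chosen generator of $H^0(\CC,\Lambda(1))=\mu_m$. Under these identifications, multiplication by $\tau$ is the identity.

Third, we have the following form of Friedlander--Voevodsky duality.

\begin{lemma}\label{duality}
Let $r\in\{0,1\}$. The complex $R\Hom(\Lambda(r)[2r],M^c(Z))$ is connected to $z(Z,r)(\Delta^\bullet)\otimes\Lambda$ by quasi-isomorphisms which commute with proper push-forward in $Z$.
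\end{lemma}

\begin{proof}
For $r=0$ this holds by construction. For $r=1$, let $C_*$ denote the Suslin complex, and consider the natural maps of complexes
\[R\Gamma(\PP^1,C_*z(Z,0))\leftarrow z(Z,0)(\PP^1\times\Delta^\bullet)\to z(Z\times\PP^1,1)(\Delta^\bullet)\to z(Z,1)(\Delta^\bullet).\]
The first two are quasi-isomorphisms by \cite[Theorems 8.1 and 7.4]{FV}. The third is push-forward along the projection. It vanishes on the pull-back of $z(Z,0)(\Delta^\bullet)$, and it induces a quasi-isomorphism on the quotient by \cite[Theorem 8.3]{FV}. It remains to tensor with $\Lambda$ and to recall that $M(\PP^1)=\Lambda\oplus\Lambda(1)[2]$.
\end{proof}

Choose an exact triangle $\Theta\to\Lambda\xrightarrow{\tau}\Lambda(1)\to\Theta[1]$, and for every motive $M$ define $\KH_a(M)\coloneqq\Hom(\Theta[a],M)$. This is a homological functor which commutes with direct sums, and it fits into a long exact sequence
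\begin{equation}\label{tau-sequence}
\cdots\to H_a(M,1)\xrightarrow{\tau}H_a(M,0)\to\KH_a(M)\to H_{a-1}(M,1)\to\cdots.
\end{equation}
The next lemma is well known; for (a), compare \cite[\S2]{Luders}.

\begin{lemma}\label{kato-motive}
\begin{enumerate}
\item[(a)] For every quasi-projective scheme $Z$ we have $\KH_a(M^c(Z))\simeq\KH_a(Z)$, compatibly with proper push-forward.
\item[(b)] If $U$ is a dense open subset of a smooth projective variety $X$, the map $\KH_a(M(U))\to\KH_a(M(X))=\KH_a(X)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x\in Z_{(a)}$, and take the limit of (\ref{tau-sequence}) for $M=M^c(U)$, as $U$ runs over the smooth dense open subsets of the closure of $x$. In degree $i$, the map $\tau$ becomes
\[H^{2a-i}(\CC(x),\Lambda(a-1))\to H^{2a-i}(\CC(x),\Lambda(a)).\]
It is bijective for $i\neq a$. For $i=a$, its source is zero and its target is $H^a(\CC(x),\Lambda)$. Hence the niveau spectral sequence of $\KH_*(M^c(-))$ has only one nonzero row, and the map $H_*(-,0)\to\KH_*$ identifies it with the corresponding row for Borel--Moore homology. That row is (\ref{kato-complex}).

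(b) If $Z$ is smooth and projective of dimension $d$ and $c\geq1$, then
\[H_i(M(Z)(c),r)=H^{2d-i}(Z,\Lambda(d+c-r)).\]
For $r=0,1$ the weight is at least $d$, so $\tau$ is bijective and $\KH_*(M(Z)(c))=0$. By the Gysin triangles and resolution of singularities, the cone of $M(U)\to M(X)$ lies in the triangulated subcategory generated by such motives.
\end{proof}

\subsection{Fibrations with a section}
We denote Lawson homology by $L_rH_i$.

\begin{thm}[Hu--Wu \cite{HW2}]\label{hu-wu}
Let $W$ be a smooth projective rationally connected complex variety. The cycle map $L_1H_i(W)\to H_i(W,\Z)$ is an isomorphism for all $i\geq2$.
\end{thm}

\begin{lemma}\label{rc-vanishing}
For $W$ as in Theorem \ref{hu-wu}, we have $\KH_a(W)=0$ for all $a>0$.
\end{lemma}

\begin{proof}
By \cite[Theorem 9.1]{SV1}, the natural map $H_i(M(W),r)\to L_rH_i(W,\Lambda)$ is bijective. Up to a unit of $\Lambda$, it carries $\tau$ to the cycle map $L_1H_i(W,\Lambda)\to H_i(W,\Lambda)$. Indeed, in both theories this map is the external product with a generator of $H_2^{\mathrm{BM}}(\A^1,\Lambda)$, followed by the inverse of flat pull-back along $W\times\A^1\to W$; see \cite{FG,FHW}. Since $H_1(W,\Z)=0$, Theorem \ref{hu-wu} and the universal coefficient sequences show that $\tau\colon H_i(M(W),1)\to H_i(M(W),0)$ is bijective for $i\geq1$. As $H_0(M(W),1)=0$, the lemma follows from (\ref{tau-sequence}).
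\end{proof}

\begin{prop}\label{section}
Let $f\colon X\to Y$ be a rationally connected fibration, with $Y$ projective. If $f$ has a rational section, then $\KH_*(f)=0$.
\end{prop}

\begin{proof}
Let $\sigma$ be a rational section, and let $\pi\colon Y\to\PP^n$ be finite and surjective. Choose a dense open subset $U\subset\PP^n$ such that $Y^\circ\coloneqq\pi^{-1}(U)$ is \'etale over $U$, the variety $X^\circ\coloneqq f^{-1}(Y^\circ)$ is smooth over $Y^\circ$, and $\sigma$ is defined on $Y^\circ$. By Lemma \ref{kato-motive}(b), we must prove that
\[f_*\colon\KH_a(M(X^\circ))\to\KH_a(M(Y^\circ))\]
is bijective. It is surjective because of $\sigma$, and for $a=0$ both sides are equal to $\Lambda$. It remains to prove injectivity for $a>0$.

Let $W\coloneqq R_{Y^\circ/U}(X^\circ)$ be the Weil restriction. It is smooth and projective over $U$, and its geometric fibers are products of fibers of $f$. By \cite[Corollary 1.3]{GHS}, a smooth compactification of $W$ is rationally connected. Hence $\KH_a(M(W))=0$ by Lemmas \ref{kato-motive}(b) and \ref{rc-vanishing}.

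Let $Y'$ be the complement of the diagonal in $Y^\circ\times_UY^\circ$. Its two projections $p_1,p_2$ are finite \'etale and define a finite correspondence $\gamma$ from $Y^\circ$ to itself. We have
\[X^\circ\times_UY^\circ=X^\circ\amalg(X^\circ\times_{Y^\circ,p_1}Y').\]
Map the first summand to $X^\circ$ by the identity, and the second by $\sigma\circ p_2$. This is a morphism $X^\circ\times_UY^\circ\to X^\circ$ over $Y^\circ$, and so it corresponds to a $U$-morphism $\iota\colon X^\circ\to W$. In the other direction, the finite \'etale projection $W\times_UY^\circ\to W$ and the evaluation map $W\times_UY^\circ\to X^\circ$ define a finite correspondence $\rho$ from $W$ to $X^\circ$. By construction,
\[\rho\circ\iota=\operatorname{id}_{X^\circ}+\sigma\circ\gamma\circ f.\]
If $\xi\in\KH_a(M(X^\circ))$ satisfies $f_*\xi=0$, it follows that $\xi=\rho_*\iota_*\xi$. This is zero, because $\iota_*\xi$ lies in $\KH_a(M(W))$.
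\end{proof}

\subsection{Degenerate fibers}
Let $A$ be $\Z$ or $\Lambda$. Following Tian, we consider four assertions, in which $X$ ranges over varieties of dimension at most $d$.
\begin{itemize}
\item[--] $\mathbf S(d,k)$: every smooth rationally connected fibration $X\to Y$ is a $k$-equivalence.
\item[--] $\mathbf F(d,k)$: every rationally connected fibration $X\to Y$ is a $k$-equivalence.
\item[--] $\mathbf D(d,k)$: if $f\colon X\to Y$ is a rationally connected fibration, and if $D\subset Y$ and $E=f^{-1}(D)_{\mathrm{red}}$ are simple normal crossing divisors, then $E\to D$ is a $k$-equivalence.
\item[--] $\mathbf R(d,k)$: if $(X,B)$ is a klt pair, every resolution of singularities $X'\to X$ is a $k$-equivalence.
\end{itemize}

\begin{thm}[{Tian \cite[Theorem 1.4]{Tian}}]\label{tian}
Let $d,k\geq0$.
\begin{enumerate}
\item[(a)] $\mathbf R(d,k)$ and $\mathbf F(d,k)$ together imply $\mathbf R(d+1,k)$ and $\mathbf D(d+1,k)$.
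\item[(b)] $\mathbf D(d,k)$ and $\mathbf S(d,k)$ together imply $\mathbf F(d,k)$.
\end{enumerate}
\end{thm}

We write $\mathbf S(k)$ for the assertion that $\mathbf S(d,k)$ holds for all $d$, and similarly for $\mathbf F$, $\mathbf D$ and $\mathbf R$. Since $\mathbf R(0,k)$ and $\mathbf F(0,k)$ are trivial, induction on $d$ gives
\begin{equation}\label{s-implies-d}
\mathbf S(k)\ \Longrightarrow\ \mathbf F(k),\ \mathbf D(k)\text{ and }\mathbf R(k)\qquad(k\geq0).
\end{equation}

Let $f\colon X\to Y$ be a smooth rationally connected fibration. By resolution of singularities, it extends to a morphism $\overline f\colon\overline X\to\overline Y$ of smooth projective varieties such that $D\coloneqq\overline Y\setminus Y$ and $E\coloneqq\overline X\setminus X$ are simple normal crossing divisors. As $f$ is proper, $E$ is the reduced inverse image of $D$. Let $f_E\colon E\to D$ be the restriction of $\overline f$. The definition (\ref{kato-complex}) yields a long exact sequence
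\begin{equation}\label{localization}
\cdots\to\KH_a(\overline f,A)\to\KH_a(f,A)\to\KH_{a-1}(f_E,A)\to\cdots.
\end{equation}

\section{The key proposition}

Throughout this section, $f\colon X\to Y$ is a smooth rationally connected fibration. All of its fibers are then rationally connected \cite[Theorem IV.3.11]{Kollar}. For $j\geq-1$, let $X_j$ be the fiber product of $j+1$ copies of $X$ over $Y$, so that $X_{-1}=Y$. The face maps $X_j\to X_{j-1}$ are projective, and we denote by $\partial$ the alternating sum of the associated push-forward maps.

\begin{prop}\label{descent}
There is a first quadrant spectral sequence
\[E^1_{j,a}=\KH_a(X_j)\ \Longrightarrow\ \KH_{j+a}(Y)\qquad(j,a\geq0),\]
with $d^1=\partial$, whose edge map $\KH_a(X)\to\KH_a(Y)$ is $f_*$.
\end{prop}

\begin{proof}
We will prove exactness for groups of cycles, then for sheaves of cycles, and finally for their Suslin complexes. Let $r\in\{0,1\}$.

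\begin{lemma}\label{exact-cycles}
For every algebraically closed field $\Omega\supset\CC$, the following complex is exact:
\[\cdots\xrightarrow{\partial}Z_r((X_1)_\Omega)\xrightarrow{\partial}Z_r((X_0)_\Omega)\xrightarrow{\partial}Z_r(Y_\Omega)\to0.\]
\end{lemma}

\begin{proof}
Sort the $r$-dimensional subvarieties of $(X_j)_\Omega$ according to the image $y\in Y_\Omega$ of their generic point. The closure of $y$ has some dimension $s\leq r$. Push-forward preserves $y$, so our complex is the direct sum over all such $y$ of the complexes
\begin{equation}\label{fiber-complex}
\cdots\to Z_{r-s}(X_y\times_yX_y)\to Z_{r-s}(X_y)\to Z_{r-s}(y)\to0,
\end{equation}
where $X_y$ is the fiber of $f_\Omega$ over $y$, and dimensions are taken over $\Omega(y)$.

The field $\Omega(y)$ is either $\Omega$ or the function field of a curve over $\Omega$. By the theorem of Graber--Harris--Starr \cite{GHS}, the smooth projective rationally connected variety $X_y$ has an $\Omega(y)$-point $v$. Push-forward along the closed immersions $(x_0,\dots,x_j)\mapsto(v,x_0,\dots,x_j)$ is a contracting homotopy of (\ref{fiber-complex}).
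\end{proof}

Consider the complex of presheaves on the category of schemes of finite type over $\CC$
\[P(r)\coloneqq\bigl(\cdots\xrightarrow{\partial}z(X_1,r)\xrightarrow{\partial}z(X_0,r)\xrightarrow{\partial}z(Y,r)\to0\bigr).\]
Recall that proper surjective morphisms are coverings for the $h$-topology.

\begin{lemma}\label{exact-sheaves}
The $h$-sheafification of $P(r)$ is exact.
\end{lemma}

\begin{proof}
Let $j\geq-1$, and let $c\in z(X_j,r)(T)$ be such that $\partial c=0$. We need an $h$-covering of $T$ over which $c$ becomes a boundary. By resolution of singularities, we may assume that $T$ is a smooth variety. Let $\Omega$ be an algebraic closure of $\CC(T)$. By Lemma \ref{exact-cycles}, there are a finite extension $L/\CC(T)$ and a cycle $b\in Z_r((X_{j+1})_L)$ such that $\partial b=c_L$.

Let $T_1$ be the normalization of $T$ in $L$. By flattening \cite[Th\'eor\`eme 5.2.2]{RG} and resolution of singularities, there is a projective birational morphism $T'\to T_1$, with $T'$ smooth, such that the closures in $X_{j+1}\times T'$ of the components of $b$ are flat over $T'$. Thus $b$ extends to an element $b'\in z(X_{j+1},r)(T')$. An element of $z(X_j,r)(T')$ is determined by its generic fiber, hence $\partial b'=c|_{T'}$. The morphism $T'\to T$ is proper and surjective, which proves the lemma.
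\end{proof}

\begin{lemma}\label{exact-suslin}
The total complex of $P(r)(\Delta^\bullet)\otimes\Lambda$ is exact.
\end{lemma}

\begin{proof}
We use the following theorem of Suslin--Voevodsky \cite[Theorem 7.6 and \S10]{SV1}. If $F$ is a presheaf on schemes of finite type over $\CC$ which admits transfer maps, and $F_h$ is the associated $h$-sheaf, then
\[\Ext^*_{\Z}(F(\Delta^\bullet),\Lambda)\simeq\Ext^*_h(F_h,\Lambda).\]
In particular, $F(\Delta^\bullet)\otimes^L\Lambda$ is exact if $F_h=0$.

In characteristic zero, the presheaves $z(X_j,r)$ are qfh-sheaves \cite[\S4.2]{SV2}, and qfh-sheaves carry functorial transfer maps \cite[\S5]{SV1}. Therefore every homology presheaf $F$ of $P(r)$ admits transfer maps. By Lemma \ref{exact-sheaves} we have $F_h=0$, and so $F(\Delta^\bullet)\otimes^L\Lambda$ is exact. As $P(r)$ is concentrated in homological degrees $\geq-1$, the hyperhomology spectral sequence shows that the total complex of $P(r)(\Delta^\bullet)\otimes^L\Lambda$ is exact. Finally, the groups $z(X_j,r)(\Delta^i)$ are free, so the derived tensor product is the ordinary one.
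\end{proof}

Let $P$ be the motive represented by $P(0)\otimes\Lambda$. Applying Lemma \ref{duality} to each $X_j$ and taking total complexes, we see that $H_*(P,r)$ is, up to a shift, the homology of $P(r)(\Delta^\bullet)\otimes\Lambda$. Lemma \ref{exact-suslin} gives
\begin{equation}\label{p-vanishes}
H_*(P,0)=H_*(P,1)=0,
\end{equation}
and so $\KH_*(P)=0$ by (\ref{tau-sequence}). In other words, if $M^c(X_\bullet)$ is the motive obtained by removing the term $z(Y,0)$ from $P(0)\otimes\Lambda$, then $M^c(X_\bullet)\to M^c(Y)$ induces an isomorphism on $\KH_*$. The filtration of $M^c(X_\bullet)$ by the index $j$ has graded pieces $M^c(X_j)[j]$. In view of Lemma \ref{kato-motive}(a), its spectral sequence has the required properties.
\end{proof}

\begin{rmk}\label{ideas}
Proposition \ref{descent} is modeled on Gillet's descent along envelopes \cite{Gillet}, that is, proper morphisms which are surjective on $F$-points for every field $F$. Our morphism $f$ is rarely an envelope, and descent does fail for cycles of higher dimension. For example, if $f$ is a conic bundle with no rational section over a surface, then $\CH_2(X)/2\to\CH_2(Y)/2$ is not surjective. The point of the proof is that, for $r$-cycles with finite coefficients, only function fields of dimension at most $r$ over algebraically closed fields have to be considered. Kato homology involves only $r=0$ and $r=1$, which is exactly the range of the Graber--Harris--Starr theorem. Sheaves of relative cycles were applied to one-cycles on rationally connected varieties by Tian in \cite{Tian2}.
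\end{rmk}

\section{Proof of Theorem \ref{mainthm}}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Suppose first that $A=\Lambda$. We claim that
\begin{equation}\label{d-implies-s}
\mathbf D(k-1)\ \Longrightarrow\ \mathbf S(k)\qquad(k\geq0).
\end{equation}
Assume $\mathbf D(k-1)$, and let $f\colon X\to Y$ be a smooth rationally connected fibration.

Consider the case where $f$ has a section. In (\ref{localization}) we have $\KH_*(\overline f)=0$ by Proposition \ref{section}, and $\KH_{a-1}(f_E)=0$ for $a\leq k+1$ by $\mathbf D(k-1)$. Hence $f$ is a $k$-equivalence.

Now let $f$ be arbitrary. For $j\geq1$, every face map $X_j\to X_{j-1}$ is a smooth rationally connected fibration with a section, given by a degeneracy map. By the case just treated, it induces an isomorphism on $\KH_a$ for $a\leq k$. Two consecutive face maps have a common section, so for given $j$ all these isomorphisms coincide. Thus, for $a\leq k$, the map $\partial\colon\KH_a(X_j)\to\KH_a(X_{j-1})$ is zero when $j$ is odd, and bijective when $j\geq2$ is even. In the spectral sequence of Proposition \ref{descent} we get
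\[E^2_{0,a}=\KH_a(X),\qquad E^2_{j,a}=0\qquad(j>0,\ a\leq k).\]
The edge map $f_*$ is therefore bijective in degrees $\leq k$ and surjective in degree $k+1$. This proves (\ref{d-implies-s}).

The assertion $\mathbf D(-1)$ is true, because $\KH_0$ is generated by closed points and $E\to D$ is surjective. Applying (\ref{d-implies-s}) and (\ref{s-implies-d}) alternately, we obtain
\[\mathbf D(-1)\Rightarrow\mathbf S(0)\Rightarrow\mathbf D(0)\Rightarrow\mathbf S(1)\Rightarrow\mathbf D(1)\Rightarrow\cdots.\]
By (\ref{s-implies-d}), $\mathbf F(k)$ holds for all $k$. This is the theorem for $A=\Lambda$.

Suppose next that $A=\Z$, and let $f\colon X\to Y$ be a rationally connected fibration with $Y$ projective. For a point $x$ of dimension $a$, the group $H^a(\CC(x),\Z)$ is torsion-free \cite[Th\'eor\`eme 3.1]{CTV} and $H^{a+1}(\CC(x),\Z)=0$. Thus (\ref{kato-complex}) is a complex of torsion-free groups, whose reduction modulo $m$ is the complex with coefficients in $\Z/m\Z$. By the first part of the proof, the groups $\KH_a(f,\Z)$ are divisible.

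They also have finite exponent, by the argument of Bloch--Srinivas \cite{BS}. Indeed, let $V$ be the generic fiber of $f$, let $K\coloneqq\CC(Y)$, and let $v\in V$ be a closed point, of degree $t$. Since $V$ is rationally connected, there is an integer $N>0$ such that
\begin{equation}\label{diagonal}
N(t\delta-v_{K(V)})=0\quad\text{in }\CH_0(V_{K(V)}),
\end{equation}
where $\delta$ is the generic point of $V$. The closure of $v$ defines a correspondence $g$ from $Y$ to $X$ with $f\circ g=t\cdot\operatorname{id}_Y$. By (\ref{diagonal}), the correspondence $N(t\cdot\operatorname{id}_X-g\circ f)$ is supported on $Z\times X$ for some proper closed subset $Z\subset X$. Let $d\coloneqq\dim X$, and let $\mathcal H^d$ be the Zariski sheaf associated with $U\mapsto H^d(U(\CC),\Z)$. Correspondences act on $\KH_a(X,\Z)=H^{d-a}(X,\mathcal H^d)$; see \cite[Appendice]{CTV}. Those supported on $Z\times X$ act by zero, since $\mathcal H^d$ vanishes on smooth varieties of dimension less than $d$. Hence $Nt$ kills the kernel and the cokernel of $f_*$. We conclude that $\KH_*(f,\Z)=0$.

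Finally, we remove the assumption that $Y$ is projective by induction on $d$. Suppose that $\mathbf R(d-1,k)$ and $\mathbf F(d-1,k)$ hold over $\Z$ for all $k$. Theorem \ref{tian}(a) gives $\mathbf R(d,k)$ and $\mathbf D(d,k)$ for all $k$. The projective case and (\ref{localization}) then give $\mathbf S(d,k)$, and Theorem \ref{tian}(b) gives $\mathbf F(d,k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-complex}]
(a) Resolving the maximal rationally connected fibration of $X$ \cite[\S IV.5]{Kollar}, we find a smooth projective variety $X'$ birational to $X$ and a rationally connected fibration $X'\to Y$ with $\dim Y<d$. Then $H^d_{\mathrm{nr}}(X,\Lambda)=\KH_d(X')\simeq\KH_d(Y)=0$.

(b) By (\ref{five-term}), the group $\Griff_1(X)$ is the cokernel of $H_3(X,\Z)\to\KH_3(X,\Z)$, and likewise for $Y$. By the niveau spectral sequence, the kernel of $H_3(Y,\Z)\to\KH_3(Y,\Z)$ is the subgroup of classes supported in dimension at most $2$. Theorem \ref{mainthm} for $a=3$ now gives the surjectivity and the description of the kernel. The kernel is finite because $f_*$ is surjective on rational homology.
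\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-field}]
Spread $V$ out to a smooth rationally connected fibration $f\colon X\to Y$ with $\CC(Y)=K$. Let $U$ run over the dense affine open subsets of $Y$, and let $f_U\colon X_U\to U$ be the restriction of $f$.

(a) The complex in the statement is the direct limit of the complexes which compute $\KH_*(f_U)$. These are exact by Theorem \ref{mainthm}.

(b) Let $C_U$ be the cone of $z(X_U,0)\to z(U,0)$, viewed as a motive with integral coefficients, and set $G_i\coloneqq\varinjlim_U\Hom(\Z(1)[i],C_U)$. The cokernel of the first map in (b) is the motivic cohomology group $H^{2e+n-1}(V,\Z(e+n-1))$, and $H^{2e+n}(V,\Z(e+n-1))=0$. By duality we obtain an exact sequence
\[G_{n+2}\to H^{2e+n-1}(V,\Z(e+n-1))\xrightarrow{\nu}K^M_{n-1}(K)\to G_{n+1}\to0,\]
where $\nu$ is the norm map. We must show that $\nu$ is bijective.

The fibers of $f$ are connected and simply connected. Since $U$ is affine, its Borel--Moore homology with coefficients in any local system vanishes in degrees less than $n$. The Leray spectral sequence then shows that $H_i^{\mathrm{BM}}(X_U(\CC),\Lambda)\to H_i^{\mathrm{BM}}(U(\CC),\Lambda)$ is bijective for $i\leq n+1$ and surjective for $i=n+2$. That is, $H_i(C_U\otimes\Lambda,0)=0$ for $i\leq n+2$. By Theorem \ref{mainthm} and (\ref{tau-sequence}), the same holds for $H_i(C_U\otimes\Lambda,1)$. As $m$ is arbitrary, $G_{n+1}$ and $G_{n+2}$ are divisible, and hence so are the kernel and the cokernel of $\nu$.

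On the other hand, in the notation of (\ref{diagonal}), the cokernel of $\nu$ is killed by $t$. The kernel is killed by $Nt$: the correspondence $V\times v$ acts through $\nu$, and a correspondence which does not dominate the first factor acts through groups $H^{2e+n-1}(Z,\Z(e+n-1))$ with $Z$ smooth of dimension less than $e$, which are zero. Therefore $\nu$ is bijective.
\end{proof}

\begin{rmk}\label{final}
(1) The proof of Theorem \ref{mainthm} also establishes $\mathbf D(k)$ and $\mathbf R(k)$ for all $k$. In particular, a variety with klt singularities has the same Kato homology as any of its resolutions.

(2) The surjectivity of $\nu$ requires neither Theorem \ref{hu-wu} nor Theorem \ref{tian}. By (\ref{p-vanishes}), there is a spectral sequence with $E^1_{j,i}=H_i(M^c((X_j)_U),1)$ converging to $H_{i+j}(M^c(U),1)$. In the limit over $U$, the terms with $i\leq n$ vanish for reasons of dimension. The edge map in degree $n+1$, which is $\nu$ modulo $m$, is therefore surjective. Taking $m=t$ shows that $\nu$ is surjective.
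\end{rmk}

\begin{thebibliography}{99}

\bibitem{BO} S. Bloch and A. Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 181--201.

\bibitem{BS} S. Bloch and V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem{CTV} J.-L. Colliot-Th\'el\`ene and C. Voisin, \emph{Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. \textbf{161} (2012), 735--801.

\bibitem{FG} E. Friedlander and O. Gabber, \emph{Cycle spaces and intersection theory}, in: Topological methods in modern mathematics, Publish or Perish, 1993, 325--370.

\bibitem{FHW} E. Friedlander, C. Haesemeyer and M. Walker, \emph{Techniques, computations, and conjectures for semi-topological $K$-theory}, Math. Ann. \textbf{330} (2004), 759--807.

\bibitem{FV} E. Friedlander and V. Voevodsky, \emph{Bivariant cycle cohomology}, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. \textbf{143}, 2000, 138--187.

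\bibitem{Gillet} H. Gillet, \emph{Homological descent for the $K$-theory of coherent sheaves}, Lecture Notes in Math. \textbf{1046}, Springer, 1984, 80--103.

\bibitem{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. \textbf{16} (2003), 57--67.

\bibitem{HW1} W. Hu and P. Wu, \emph{One-cycles on rationally connected varieties}, arXiv:2612.01264.

\bibitem{HW2} W. Hu and P. Wu, \emph{The integral Lawson cycle map for one-cycles on rational connected varieties}, arXiv:2612.14622.

\bibitem{IHC} \emph{The integral Hodge conjecture for one-cycles on rationally connected varieties}, arXiv:2612.11775.

\bibitem{Izq} D. Izquierdo, \emph{On a conjecture of Kato and Kuzumaki concerning Fano hypersurfaces}, Algebra Number Theory \textbf{12} (2018), 429--454.

\bibitem{ILA} D. Izquierdo and G. Lucchini Arteche, \emph{Homogeneous spaces, algebraic $K$-theory and cohomological dimension of fields}, J. Eur. Math. Soc. \textbf{24} (2022), 2169--2189.

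\bibitem{Kato} K. Kato, \emph{A Hasse principle for two dimensional global fields}, J. Reine Angew. Math. \textbf{366} (1986), 142--183.

\bibitem{KK} K. Kato and T. Kuzumaki, \emph{The dimension of fields and algebraic $K$-theory}, J. Number Theory \textbf{24} (1986), 229--244.

\bibitem{KS} M. Kerz and S. Saito, \emph{Cohomological Hasse principle and motivic cohomology for arithmetic schemes}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{115} (2012), 123--183.

\bibitem{Kollar} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Luders} M. L\"uders, \emph{On analogues of the Kato conjectures and proper base change for $1$-cycles on rationally connected varieties}, arXiv:2409.14497.

\bibitem{MVW} C. Mazza, V. Voevodsky and C. Weibel, \emph{Lecture notes on motivic cohomology}, Clay Math. Monogr. \textbf{2}, Amer. Math. Soc., 2006.

\bibitem{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

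\bibitem{SV1} A. Suslin and V. Voevodsky, \emph{Singular homology of abstract algebraic varieties}, Invent. Math. \textbf{123} (1996), 61--94.

\bibitem{SV2} A. Suslin and V. Voevodsky, \emph{Relative cycles and Chow sheaves}, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. \textbf{143}, 2000, 10--86.

\bibitem{Tian} Z. Tian, \emph{Zero cycles on rationally connected varieties over Laurent fields}, arXiv:2010.04996.

\bibitem{Tian2} Z. Tian, \emph{Local-global principle and integral Tate conjecture for certain varieties}, arXiv:2211.15915.

\bibitem{TX} Z. Tian and Z. Xu, \emph{Integral Tate conjecture for one-cycles and local-global principle for rationally connected varieties}, arXiv:2612.03876.

\bibitem{Voe} V. Voevodsky, \emph{Triangulated categories of motives over a field}, in: Cycles, transfers, and motivic homology theories, Ann. of Math. Stud. \textbf{143}, 2000, 188--238.

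\bibitem{Voe2} V. Voevodsky, \emph{On motivic cohomology with $\mathbf Z/l$-coefficients}, Ann. of Math. (2) \textbf{174} (2011), 401--438.

\bibitem{Voisin} C. Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, Adv. Stud. Pure Math. \textbf{45} (2006), 43--73.

\end{thebibliography}

\end{document}
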